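\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\bbL}{\mathbb L}
\renewcommand{\P}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\cK}{\mathcal K}

\begin{document}
\title[An ideal glass transition]{Kinetically constrained lattice gases: an ideal glass transition in every dimension $d\geq2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In a kinetically constrained lattice gas a particle can jump only when its surroundings leave it enough room. These models were designed to test whether caging alone can arrest diffusion below close packing. For the Kob--Andersen models it is known that it cannot. We prove that it does for the spiral lattice gas on $\Z^2$ and for an extension of this gas to every dimension $d\geq3$. Below a critical density $\rho_c\in(0,1)$ the process is ergodic and a tracer converges to a non-degenerate Brownian motion. At and above $\rho_c$ the tracer is confined to a finite cage, and with positive probability it never moves, so the transition is discontinuous. As $\rho\uparrow\rho_c$ the mean square displacement develops a plateau and the self-diffusion matrix vanishes with an essential singularity of Vogel--Fulcher type. In the plane, $\rho_c$ is the threshold of oriented site percolation.
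\end{abstract}
\maketitle

{\sl MSC 2020 subject classifications}: 60K35, 82C22, 82B43

{\sl Keywords}: kinetically constrained models, tagged particle, glass transition, spiral model, Lipschitz percolation

\section{Introduction}

Kinetically constrained lattice gases (KCLG) are exclusion processes on $\Z^d$ in which a jump to an empty neighboring site requires a suitable pattern of vacancies nearby. A jump and its reverse obey the same requirement, so all Bernoulli product measures are reversible. The statics are thus trivial, and whatever happens when the density $\rho$ increases is a purely dynamical effect.

The models come from the physics of glasses (see \cite{HT} for a survey). A molecule in a dense liquid is caged by its neighbors, and the question is whether this mechanism can by itself produce an \emph{ideal glass transition}. Such a transition has three features. A tagged particle, or tracer, diffuses below a density $\rho_c<1$ and is trapped above it. Ergodicity breaks discontinuously, a positive fraction of the particles being frozen already at $\rho_c$. Finally, just below $\rho_c$ the system looks frozen for a very long time. Kob and Andersen \cite{KA} proposed, on numerical evidence, that their lattice gas undergoes a transition of this kind.

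Let us review what has been proved.

\smallskip\noindent
\emph{Non-cooperative models.} Here a finite group of vacancies can travel through any configuration and unblock any jump. The tracer then diffuses at every $\rho<1$ \cite{BeT,Sh2}. For the special case of dimension one, see \cite{Sh3}.

\smallskip\noindent
\emph{Kob--Andersen models.} No such group exists for these models, and yet they have no transition. They are ergodic at every $\rho<1$ \cite{TBF1,CMRT}, and Blondel and Toninelli \cite{BT} proved that the self-diffusion matrix is non-degenerate at every $\rho<1$. Later works estimated the self-diffusion coefficient \cite{ES}, the relaxation time \cite{MST} and the bulk diffusion coefficient \cite{Sh1} as $\rho\to1$.

\smallskip\noindent
\emph{Jamming percolation.} Toninelli, Biroli and Fisher \cite{TBF2} found planar rules for which particles do freeze below close packing. The simplest is the spiral rule. For the cellular automaton that deletes unblocked particles, Toninelli and Biroli \cite{TB1,TB2} showed that the threshold is that of oriented percolation. They also proved discontinuity, assuming a conjecture on the anisotropy of critical oriented percolation. Anisotropy was later established for the bond model in \cite{DTT}. These results concern dynamics in which particles can be created and destroyed. The spiral \emph{lattice gas}, in which they are conserved and a tracer can be followed, has been studied by simulations and heuristic arguments \cite{SL,GTS,STS}. As far as we know, an ideal glass transition had not been proved for any conservative dynamics on $\Z^d$, $d\geq2$.

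\smallskip
In this paper we prove that the spiral lattice gas has all three features (Theorem~\ref{main}). We prove the same in every dimension $d\geq3$, for a gas in which the blocking paths of the spiral rule are replaced by Lipschitz hypersurfaces. This gas differs from the three-dimensional one of \cite{GTS}, where blocking is still due to paths and where simulations place freezing and caging at different densities \cite{STS}.

There are two main difficulties. Below $\rho_c$, unblocked particles cannot be deleted and have to be carried away. We show that a large finite hole can nevertheless travel at every $\rho<\rho_c$. A tracer sitting in the hole can then be compared with a percolation network, as in \cite{BT}. At $\rho_c$, we need to know that the blocking surfaces are flat. The planar tools of \cite{DTT} are not available in higher dimension, and we give a different argument, valid for all $d$.

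The paper is organized as follows. Section~\ref{s:model} contains the model and the main theorem. In Section~\ref{s:sheets} we introduce the blocking surfaces and define $\rho_c$. Their flatness is proved in Section~\ref{s:flat} and used in Section~\ref{s:cages} to confine the tracer. In Section~\ref{s:hole} we construct the moves of the hole. In Section~\ref{s:comp} we deduce ergodicity and a lower bound on the diffusion matrix, and we complete the proof.

\section{Model and results}\label{s:model}

Fix $d\geq2$. We write $e_1,\dots,e_d$ for the basis vectors, $x\sim y$ for nearest neighbors and $|\cdot|$ for the Euclidean norm. We set $B_r=\{x\in\Z^d:|x|\leq r\}$ and $\Lambda_r=[-r,r]^d\cap\Z^d$. Connectedness refers to nearest neighbors, and diameters are measured in the sup norm. The positive constants $c,C$ depend only on $d$ and may change from line to line.

Configurations are elements $\eta\in\{0,1\}^{\Z^d}$, with $\eta(x)=1$ if $x$ is occupied. We denote by $\eta^{xy}$ the configuration with the values at $x$ and $y$ exchanged, and we put $(\tau_x\eta)(y)=\eta(x+y)$. For $\rho\in(0,1)$, $\mu$ is the Bernoulli product measure of density $\rho$ and $\mu_0=\mu(\cdot\,|\,\eta(0)=1)$.

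For $i\neq j$ let $\e_{ij}=\operatorname{sign}(j-i)$ and
\[
A_{ij}^{\pm}=\pm\{e_j,\ e_j+\e_{ij}e_i\}.
\]

\begin{definition}
A site $x$ is \emph{$i$-locked} if each of the $2(d-1)$ pairs $x+A_{ij}^\pm$, $j\neq i$, contains a particle. It is \emph{free} if it is $i$-locked for no $i$. For $x\sim y$ we set $c_{xy}(\eta)=1$, and call the jump from $x$ to $y$ \emph{allowed}, if
\[
\eta(x)=1,\qquad \eta(y)=0,\qquad x\text{ is free in }\eta,\qquad y\text{ is free in }\eta^{xy}.
\]
Otherwise $c_{xy}(\eta)=0$.
\end{definition}

For $d=2$ the pairs are $\pm\{(0,1),(1,1)\}$ and $\pm\{(1,0),(1,-1)\}$, and this is the spiral lattice gas. In any dimension, the reverse of an allowed jump is allowed, and an allowed jump remains allowed when other particles are removed. Only sites at sup distance at most one from $x$ or $y$ are inspected. An \emph{allowed path} is a finite sequence of allowed jumps. It is \emph{inside} a set if all the inspected sites belong to that set.

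The gas has generator
\[
\cL_{\rm env}f(\eta)=\sum_x\sum_{y\sim x}c_{xy}(\eta)\,[f(\eta^{xy})-f(\eta)]
\]
and is reversible with respect to $\mu$. We start it from $\mu_0$ and let $X_t$ be the position of the particle initially at the origin. The configuration seen from this tracer is reversible with respect to $\mu_0$, with generator
\[
\cL f(\eta)=\sum_{x\neq0}\sum_{y\sim x}c_{xy}(\eta)[f(\eta^{xy})-f(\eta)]+\sum_{y\sim0}c_{0y}(\eta)[f(\tau_y\eta^{0y})-f(\eta)].
\]
We call either process \emph{ergodic} if $0$ is a simple eigenvalue of its generator in $L^2$. The following result is classical; see also \cite[Section 2]{BT}.

\begin{proposition}[\cite{KV,DFGW,Sp}]\label{KV}
If $\cL$ is ergodic, then $\e X_{\e^{-2}t}$ converges in law as $\e\to0$, in $D([0,\infty),\R^d)$, to a Brownian motion with covariance $2D(\rho)t$. For $u\in\R^d$ one has $2\,u\cdot D(\rho)u=\inf_f\mathcal D_u(f)$, where the infimum is over local functions and
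\begin{multline*}
\mathcal D_u(f)=\sum_{x\neq0}\sum_{y\sim x}\mu_0\big(c_{xy}[f(\eta^{xy})-f(\eta)]^2\big)\\
+\sum_{y\sim0}\mu_0\big(c_{0y}[u\cdot y+f(\tau_y\eta^{0y})-f(\eta)]^2\big).
\end{multline*}
\end{proposition}

Our main result involves a correlation length $\xi(\rho)$, which is defined in \eqref{xi} by a static percolation problem.

\begin{theorem}\label{main}
For every $d\geq2$ there exist $\rho_c\in(0,1)$ and $\beta>0$ such that the following hold.
\begin{enumerate}[(i)]
\item If $\rho<\rho_c$, then $\cL_{\rm env}$ and $\cL$ are ergodic and $D(\rho)$ is positive definite.
\item If $\rho\geq\rho_c$, then for all $r\geq1$
\[
\P\Big(\sup_{t\geq0}|X_t|\geq r\Big)\leq Ce^{-r^\beta},\qquad \P(X_t=0\text{ for all }t)\geq c.
\]
\item If $\delta=\rho_c-\rho>0$ is small enough, then $c\,\delta^{-1/d}\leq\xi=\xi(\rho)<\infty$ and
\[
e^{-C\xi^d}\leq u\cdot D(\rho)u\leq Ce^{-\xi^\beta}\qquad\text{for all unit vectors }u.
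\]
Moreover, with $T=e^{\xi^\beta}$,
\[
\E\Big(\sup_{t\leq T}|X_t|^2\Big)\leq C,\qquad\P(X_t=0\text{ for all }t\leq T)\geq c.
\]
\item If $d=2$, then $\rho_c$ is the critical probability of oriented site percolation on the square lattice, and for small $\delta>0$ and unit $u$
\[
\exp(-\delta^{-C})\leq u\cdot D(\rho)u\leq\exp(-\delta^{-c}).
\]
\end{enumerate}
\end{theorem}

\begin{remark}
By (i) and (ii), the probability that the tracer never moves jumps at $\rho_c$ from $0$ to a positive value. By (iii), $D(\rho)\leq C\exp(-c\,\delta^{-\beta/d})$ in every dimension, and $\log\log(1/D)$ is of order $\log\xi$. We do not determine the exact exponent. For $d\geq3$ we also do not prove that $\xi$ is at most a power of $1/\delta$.
\end{remark}

Besides the Harris and BK inequalities \cite{Gr}, we use two facts from percolation theory.
\begin{enumerate}
\item[(P1)] Given $p<1$ and a range $r$, any $\{0,1\}$-valued field on $\Z^d$ with dependence range $r$ and marginals close enough to $1$ dominates the Bernoulli field of parameter $p$ \cite{LSS}.
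\item[(P2)] For Bernoulli site percolation on $\Z^{d-1}\times\Z$ with parameter close enough to $1$, there is almost surely a function $z:\Z^{d-1}\to\Z$ whose graph is open and whose values at neighboring points differ by at most one \cite{DDGHS}.
\end{enumerate}

\section{Sheets, critical density and characteristic lengthscale}\label{s:sheets}

Put $k=d-1$ and $\bbL=\{(y,h)\in\Z^k\times\Z:\ h+\sum_jy_j\text{ is even}\}$. A \emph{height function} is a map $G:\Z^k\to\Z$ with graph in $\bbL$ such that $|G(y)-G(y')|=1$ for $y\sim y'$. For each $i$, the map
\[
x\longmapsto\big((x_j)_{j\neq i},\,H_i(x)\big),\qquad H_i(x)=2x_i-\sum_{j\neq i}\e_{ij}x_j,
\]
is a bijection from $\Z^d$ to $\bbL$. If it sends $x$ to $(y,h)$, it sends $x+A^\pm_{ij}$ to the pair formed by $(y\pm e_j,h-1)$ and $(y\pm e_j,h+1)$.

An \emph{$i$-sheet} is the preimage of the graph of a height function. Equivalently, it is a set $\{x:x_i=g((x_j)_{j\neq i})\}$, where the increments of $g$ in direction $e_j$ belong to $\{0,\e_{ij}\}$. Two properties follow from the definition.
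\begin{enumerate}
\item[(S1)] If $x$ lies on an $i$-sheet, each pair $x+A_{ij}^\pm$ contains a site of that sheet.
\item[(S2)] A connected set with sites on both sides of a sheet meets the sheet.
\end{enumerate}
For (S2), note that $x_i-g((x_j)_{j\neq i})$ changes by at most one across a bond. An \emph{$m$-patch} is the part of a sheet lying over a cube of $m^k$ sites of $\Z^k$, provided this part is fully occupied. Any function on a cube with the above increments extends to a sheet, by reflecting the corresponding height function across the faces.

In this section and the next we regard $\mu$ as a measure on $\{0,1\}^{\bbL}$. It is invariant under translations by $\bbL$, under $h\mapsto-h$, and under signed permutations of the coordinates of $y$. We say that $G$ is \emph{occupied over} $A\subset\R^k$ if $(y,G(y))$ is occupied for all $y\in A\cap\Z^k$. For even $n\geq2$ let
\[
\pi_n(\rho)=\mu\big(\text{some $G$ with $0\leq G(0)<n$ is occupied over }[0,n)^k\big),
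\]
and define
\begin{equation}\label{xi}
\xi(\rho)=\inf\{n\text{ even}:\pi_n(\rho)\leq1/10\},\qquad\rho_c=\sup\{\rho:\xi(\rho)<\infty\}.
\end{equation}

\begin{lemma}\label{length}
For every integer $M\geq1$ we have $\pi_{Mn}\leq M(3\pi_n)^M$. Moreover $\rho_c>0$, $\xi(\rho)$ is finite if and only if $\rho<\rho_c$, and in that case $\xi(\rho)\geq c(\rho_c-\rho)^{-1/d}$.
\end{lemma}

\begin{proof}
A function contributing to $\pi_{Mn}$ is occupied over the disjoint cubes $jne_1+[0,n)^k$, $0\leq j<M$. The integers $\lfloor G(jne_1)/n\rfloor$ start from one of $M$ values and change by at most one at each step. A union bound and independence give the first claim.

Each $\pi_n$ is a nondecreasing polynomial in $\rho$ with $\pi_n(0)=0$ and $\pi_n(1)=1$. Hence $\rho_c>0$. If $\xi=\xi(\rho)$ is finite, then $\pi_{4\xi}(\rho)\leq4(0.3)^4<0.04$, so by continuity $\rho<\rho_c$. In particular $\xi(\rho_c)=\infty$, and thus $\pi_{4\xi}(\rho_c)>0.1$. The event defining $\pi_{4\xi}$ depends on at most $C\xi^d$ sites. The monotone coupling then gives $C\xi^d(\rho_c-\rho)\geq0.06$.
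\end{proof}

\begin{remark}\label{OP}
If $d=2$, then $\pi_n$ is the probability that an occupied oriented path with $n$ sites starts from a given set of $n/2$ sites. Above the oriented percolation threshold it is bounded away from zero, so $\xi=\infty$ by Lemma~\ref{length}. Below the threshold the cluster of a site has finite mean size \cite{AB}, so $\pi_n\to0$. Therefore $\rho_c$ equals this threshold.
\end{remark}

The next lemma says that \emph{tilted} patches can be likely only above $\rho_c$. Gluing local pieces along a coarse Lipschitz surface is an idea from the theory of interface pinning \cite{DDS}.

\begin{lemma}\label{tents}
There are $\kappa_0>0$ and $w_0<\infty$ with the following property. Let $\ell\geq w_0$, $\theta\in\R^k$ and $w=|\theta|\ell\geq w_0$. Suppose that at density $\rho\in(0,1]$, with probability larger than $1-\kappa_0$, some $G$ is occupied over $[-\ell,\ell]^k$ and satisfies $|G(y)-\theta\cdot y|\leq\kappa_0w$ at all sites of this cube. Then $\rho>\rho_c$. In particular $\rho_c<1$.
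\end{lemma}

\begin{proof}
The hypothesis persists when $\rho$ is slightly decreased, so it is enough to show that it implies $\xi(\rho)=\infty$.

Let $\varphi(y)=\max_\sigma(\sigma\theta)\cdot y$, where $\sigma$ ranges over signed permutations, and let $v=w/\sqrt k$. Then $v|y|_\infty/\ell\leq\varphi(y)\leq kv|y|_\infty/\ell$. Call \emph{tent} a height function that is occupied over $[-\ell,\ell]^k$ and is within $\kappa_0w$ of $-\varphi$ there. A minimum of height functions is a height function. Taking the minimum over the slopes $\sigma\theta$, we see that a tent exists with probability at least $1-C\kappa_0$. If $\kappa_0$ is small and $w_0$ is large, a tent satisfies
\begin{equation}\label{tent}
G(y)\geq-\frac v8\ \text{ if }|y|_\infty\leq\frac{\ell}{16k},\qquad G(y)\leq-\frac v2\ \text{ if }\ell-1<|y|_\infty\leq\ell.
\end{equation}

Choose even integers $r\in[\ell/(32k),\ell/(16k)]$ and $h\in[v/(600k^2),v/(300k^2)]$. Declare $(p,z)\in\Z^k\times\Z$ open if there is a tent translated by $(rp,hz)$. The dependence range of this field is bounded in terms of $d$. By (P1) and (P2), for $\kappa_0$ small there is almost surely a $1$-Lipschitz function $z(p)$ with open graph. Let $G_p$ be the corresponding translated tents, and set
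\[
G^*(y)=\max\{G_p(y):|y-rp|_\infty\leq\ell\}.
\]

Suppose that $\ell-1<|y-rp|_\infty\leq\ell$, and pick $p'$ with $|y-rp'|_\infty\leq r$. Then $h|z(p)-z(p')|\leq33k^2h\leq v/8$, and \eqref{tent} gives $G_{p'}(y)>G_p(y)$. So the maximum at $y$ is attained by a tent whose cube contains all the neighbors of $y$. It follows that $G^*(y')\geq G^*(y)-1$ whenever $y'\sim y$. By symmetry and parity, $G^*$ is a height function, and it is occupied over $\Z^k$.

By translation invariance, with positive probability such a function passes through $(0,0)$. Thus $\inf_n\pi_n>0$, and $\xi(\rho)=\infty$ by Lemma~\ref{length}. For the last assertion take $\rho=1$, $\theta=e_1$ and $\ell$ large.
\end{proof}

\section{Flatness of critical sheets}\label{s:flat}

We now show that at $\rho_c$ an occupied sheet of lateral size $n$ has height fluctuations of order at most $n^{1-\alpha}$. The rise of a sheet along a segment is subadditive. If subadditivity were almost an equality, tilted patches would be likely, which Lemma~\ref{tents} forbids. For $k=1$ this is a quantitative form of the proof that the edge speed of critical oriented percolation is zero \cite{Du}.

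Unless otherwise stated, $\rho=\rho_c$ in this section. We extend height functions to $\R^k$ by multilinear interpolation, so that they are $\sqrt k$-Lipschitz, and we write $B(x,r)$ for closed balls of $\R^k$. A number is \emph{dyadic} if it belongs to $\{1,2,4,\dots\}$. Given $x\in\R^k$ and a unit vector $u$, consider the cylinders
\[
\Pi_n(s,t)=\{y\in\R^k:\ s<u\cdot(y-x)<t,\ \operatorname{dist}(y,x+\R u)\leq n\}.
\]
For $h\in\R$ define the \emph{climb}
\[
W_n(x,u,h)=\sup\,(G(x+tu)-h)^+ .
\]
The supremum is over $0\leq s\leq t\leq n$ and over all $G$ that are occupied over $\Pi_n(s,t)$ and satisfy $G(x+su)\leq h$; it is $0$ if there are none. Note that $W_n\leq\sqrt k\,n$. Set
\[
a_n=\max\Big\{1,\ \sup_{x,u,h}\E\,W_n(x,u,h)\Big\}.
\]
By the symmetry $h\mapsto-h$, every estimate on climbs has a mirror version for descents.

\begin{lemma}\label{climb}
Fix $x,u,h$ and $n$.
\begin{enumerate}[(a)]
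\item For all $\lambda>0$, $\mu(W_n(x,u,h)>\lambda a_n)\leq Ce^{-c\lambda}$.
\item For each integer $M$ there is a random variable $Z\geq0$, with $\E Z^2\leq CMa_n^2$, such that
\[
G(x+tu)\leq h+(t/n+1)a_n+Z
\]
whenever $0\leq s\leq t\leq Mn$, $G$ is occupied over $\Pi_n(s,t)$ and $G(x+su)\leq h$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $E(h,w)$ be the event that some $G,s,t$ as in the definition of $W_n(x,u,h)$ satisfy $G(x+tu)\geq h+w$. It is increasing, depends on finitely many sites, and has probability at most $1/2$ for $w=2a_n$. Cut the cylinder at a point where $G$ equals $h+w$. This shows that $E(h,w+w')$ implies the disjoint occurrence of $E(h,w)$ and $E(h+w,w')$. By the BK inequality, $\mu(E(h,2ja_n))\leq2^{-j}$.

(b) Let $U_0=h$ and $U_j=U_{j-1}+W_n(x+(j-1)nu,u,U_{j-1})$. By induction on $j$, any $G$ as in the statement satisfies $G(x+t'u)\leq U_j$ for all $t'\in[s,t]$ with $t'\leq jn$. The cylinders $\Pi_n((j-1)n,jn)$ are disjoint. Hence, given the previous increments, $U_j-U_{j-1}$ has mean at most $a_n$ and, by (a), variance at most $Ca_n^2$. Let $Z$ be the maximum over $0\leq j\leq M$ of the martingale part of $U_j-h$, and apply Doob's inequality.
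\end{proof}

Climbs control $G$ only along a segment. A chaining argument extends the control to a ball.

\begin{lemma}\label{chain}
Let $r$ be dyadic and $v\geq1$. Assume that $a_n\leq v(n/r)^{1/2}$ for all dyadic $n\leq r$. Fix $x$, $h$ and $\lambda\geq1$. With probability at least $1-Ce^{-c\lambda}$, every $G$ occupied over $B(x,2r)$ with $G(x)\leq h$ satisfies $G\leq h+\lambda v$ on $B(x,r)$.
\end{lemma}

\begin{proof}
For $0\leq j\leq\log_2r$ take a $2^{-j}r$-dense subset $\mathcal N_j$ of $B(x,r)$ with at most $C2^{jk}$ points, and with $\mathcal N_0=\{x\}$. Put $h_0=h$ and $h_{j+1}=h_j+(\lambda+C_0j)2^{-j/2}v$. Join each $y\in\mathcal N_{j+1}$ to a point $y'\in\mathcal N_j$ within distance $n=2^{-j}r$.

By Lemma~\ref{climb}(a), the climb $W_n$ from $(y',h_j)$ in the direction of $y$ exceeds $h_{j+1}-h_j$ with probability at most $Ce^{-c(\lambda+C_0j)}$. For $C_0$ large, these bounds sum over $j$ and $y$ to at most $Ce^{-c\lambda}$. Outside the union of these events, $G\leq h_j$ on $\mathcal N_j$ for every $j$. The last net is $1$-dense, so $G\leq h+C\lambda v$ on $B(x,r)$. It remains to rescale $\lambda$.
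\end{proof}

\begin{proposition}\label{flat}
There is $\alpha\in(0,1/2]$ such that $a_n\leq Cn^{1-\alpha}$ for all dyadic $n$.
\end{proposition}

\begin{proof}
We choose, in this order and depending only on $d$, a small $\gamma>0$, a large integer $J$, a large dyadic $M$, and $\alpha\in(0,1/2]$ with $M^\alpha\leq1+\gamma^2$. In this proof $C$ does not depend on these parameters.

Suppose that $a_nn^{\alpha-1}$ is unbounded. Looking at its record values, we find dyadic $N$ with $N$ and $w=a_N$ arbitrarily large and
\begin{equation}\label{record}
a_n\leq(n/N)^{1-\alpha}w\qquad\text{for all dyadic }n\leq N.
\end{equation}
Let $\sigma=w/N$ and $n=N/M$, so that $a_n\leq(1+\gamma^2)w/M$. Apply Lemma~\ref{climb}(b) and put $Y=2\gamma^2w+Z$. For each fixed $x,u,h$ we obtain
\begin{equation}\label{lip}
G(x+tu)\leq h+\sigma t+Y
\end{equation}
whenever $0\leq s\leq t\leq N$, $G$ is occupied over $\Pi_n(s,t)$ and $G(x+su)\leq h$. For $M$ large,
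\begin{equation}\label{Y}
\E Y\leq3\gamma^2w,\qquad\mu(Y>\gamma w)\leq C/(\gamma^2M).
\end{equation}
Below we use \eqref{lip} and its mirror version at most $C2^{Jk}$ times, always with deterministic $x,u,h$. We work on the event that $Y\leq\gamma w$ in each of these uses. For $M$ large it has probability at least $1-\gamma$.

\smallskip
\emph{Step 1: a sheet of almost maximal slope is likely.} Choose $x,u,h$ such that $W=W_N(x,u,h)$ has mean at least $(1-\gamma^2)w$. By \eqref{lip} we have $W\leq w+Y$, so by \eqref{Y}
\[
\E(w-W)^+=w-\E W+\E(W-w)^+\leq4\gamma^2w .
\]
Hence, with probability at least $1-4\gamma$, there are $0\leq s\leq t\leq N$ and $G$ occupied over $\Pi_N(s,t)$ such that
\[
G(x+su)\leq h,\qquad G(x+tu)\geq h+(1-\gamma)w .
\]

Let $A(y)=h+\sigma u\cdot(y-x)$. Apply \eqref{lip} from $x$ in direction $u$ at level $h$. Apply its mirror version from $x+Nu$ in direction $-u$ at level $h+(1-\gamma)w$. We get
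\begin{equation}\label{axis}
-2\gamma w\leq(G-A)(x+t'u)\leq\gamma w\qquad\text{for }s\leq t'\leq t.
\end{equation}
Taking $t'=s$ and $t'=t$ gives $s\leq2\gamma N$ and $t\geq(1-2\gamma)N$. In particular $G$ is occupied over $B(x_0,3N/8)$, where $x_0=x+Nu/2$.

\smallskip
\emph{Step 2: this sheet is almost affine near $x_0$.} We use the fact that a Lipschitz function which attains its Lipschitz constant along a segment is squeezed between two tangent cones; compare \cite{Fi}. Let $x_\pm=x_0\pm Nu/4$, $\ell=\sqrt\gamma N$ and $r=2^{-J}N$. Let $\mathcal N$ be an $r$-dense subset of $x_0+[-2\ell,2\ell]^k$ with at most $C2^{Jk}$ points.

For $y\in\mathcal N$ we have $|y-x_-|\leq u\cdot(y-x_-)+C\ell^2/N$, and $\sigma\ell^2/N=\gamma w$. The $n$-neighborhood of the segment $[x_-,y]$ lies in $B(x_0,3N/8)$. So \eqref{axis} at $x_-$ and \eqref{lip} along this segment give
\[
G(y)\leq A(x_-)+\sigma|y-x_-|+2\gamma w\leq A(y)+C\gamma w.
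\]
The mirror argument from $x_+$ gives $G(y)\geq A(y)-C\gamma w$.

By \eqref{record}, Lemma~\ref{chain} applies with $v=2^{-J/2}w$. Use it and its mirror version at each $y\in\mathcal N$, with $\lambda=\gamma2^{J/2}$ and levels $A(y)\pm C\gamma w$. The total probability of failure is at most $C2^{Jk}\exp(-c\gamma2^{J/2})$, which is less than $\gamma$ for $J$ large. Also, $A$ varies by at most $2^{-J}w\leq\gamma w$ over a distance $r$.

Altogether, with probability at least $1-6\gamma$, some $G$ is occupied over $x_0+[-2\ell,2\ell]^k$ and satisfies there
\[
|G-A|\leq C\gamma w=C\sqrt\gamma\,\sigma\ell .
\]
Translate by a point of $\bbL$ closest to $(x_0,A(x_0))$. If $\gamma$ is small and $N$ is large, the hypothesis of Lemma~\ref{tents} holds at $\rho_c$ with $\theta=\sigma u$. This gives $\rho_c>\rho_c$, a contradiction.
\end{proof}

Patches exist up to the correlation length, and they are flat. They must therefore be abundant.

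\begin{proposition}\label{walls}
Let $\rho\in(0,1)$ and let $r$ be dyadic with $C\leq r\leq\xi(\rho)^{1/2}$. Let $I$ be an interval of length at least $r^{1-\alpha/4}$. With probability at least $1-\exp(-cr^{\alpha/4})$, some $G$ is occupied over $B(0,r)$ and takes its values in $I$ there.
\end{proposition}

\begin{proof}
By monotonicity we may assume $\rho\leq\rho_c$. Fix an even integer $v$ between $r^{1-\alpha/2}$ and $2r^{1-\alpha/2}$. Call $(y,h)\in\bbL$ \emph{steep} if some $G$ with $G(y)=h$ is occupied over $B(y,2r)$ and differs from $h$ by more than $v$ somewhere in $B(y,r)$. This event is increasing. By Proposition~\ref{flat} and Lemma~\ref{chain}, it has probability at most $C\exp(-cr^{\alpha/2})$.

Let $q$ be the probability that some $G$ with $0\leq G(0)<v$ is occupied over $B(0,2r)$. We claim that $q>1/50$. Put $L=2\lceil r^{3/2}\rceil$, so that $L<\xi(\rho)$. The points
\[
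y_j=(2r,\dots,2r)+5jre_1,\qquad0\leq j<M=\lfloor L/(10r)\rfloor,
\]
are the centers of disjoint balls of radius $2r$ contained in $[0,L)^k$. Suppose that $G$ contributes to $\pi_L$ and that no point of $[0,L]^k\times[-CL,CL]$ is steep. Then the integers $\lfloor G(y_j)/v\rfloor$ change by at most $5$ at each step. Therefore
\[
\tfrac1{10}<\pi_L\leq CL^d\exp(-cr^{\alpha/2})+CL(11q)^M .
\]
For large $r$ this is impossible if $q\leq1/50$, and the claim follows.

Discard the event that some $(0,h)$ with $0\leq h<v$ is steep. With probability at least $1/100$, some $G$ is then occupied over $B(0,r)$ with values in $[-v,2v]$. The interval $I$ contains $cr^{\alpha/4}$ disjoint even translates of $[-v,2v]$, and the corresponding events are independent.
\end{proof}

In the plane we can also bound $\xi$ from above, using Durrett's comparison of right edges \cite{Du}.

\begin{lemma}\label{planar}
If $d=2$ and $\delta=\rho_c-\rho>0$ is small, then $\xi(\rho)\leq C\delta^{-4/\alpha}$.
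\end{lemma}

\begin{proof}
Let $r_n$ be the largest value of $G(n)$ over all $G$ occupied over $\{1,\dots,n\}$ with $G(0)\leq0$. We first show that $\E_{\rho_c}r_n-\E_\rho r_n\geq2\delta n$.

Raise the density from $\rho$ to $\rho_c$ in the columns $t=1,\dots,n$, one at a time. When column $t$ is treated, with probability $\delta$ the site $(t,r_{t-1}+1)$ turns from empty to occupied. This adds a point $h$ above all the heights previously reachable in column $t$. The final maximum from a union of starting sets is the maximum of the separate outcomes. So the expected gain in $r_n$ is at least the gain from adding $h$ to the full half-line $\{h-2,h-4,\dots\}$. By translation invariance the latter is $2$, which proves the inequality.

Since $r_n\leq W_n(0,e_1,0)$, Proposition~\ref{flat} gives a large dyadic $n\leq C\delta^{-1/\alpha}$ with $\E_\rho r_n\leq-1$. We may assume $\xi(\rho)>2n$, so that $\pi_{2n}>1/10$. Using disjoint windows of starting heights, we get $\mu(r_n<-Cjn)\leq0.9^j$ for all $j\geq1$. Also $r_n\leq n$. Now $r_{Mn}$ is dominated by a sum of $M$ independent copies of $r_n$, so Bernstein's inequality gives $\mu(r_{Mn}\geq0)\leq\exp(-cM/n^2)$.

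By reflection, an occupied path from $(0,0)$ reaches column $Mn$ with probability at most twice this bound. Taking $M=n^3$ and summing over starting points gives $\pi_{n^4+2}\leq1/10$.
\end{proof}

\section{Cages}\label{s:cages}

We return to $\Z^d$. The next definition describes the regions in which the dynamics can possibly act.

\begin{definition}
A finite set \emph{melts} in $\eta$ if it can be ordered as $x_1,\dots,x_n$ so that each $x_t$ is either empty in $\eta$, or free in the configuration whose only empty sites are $x_1,\dots,x_{t-1}$. A \emph{cavity} is a nonempty connected set that melts.
\end{definition}

That a given set melts is a decreasing event. Initial segments of the ordering melt. So do the connected components of a melting set, because each set $\{x\}\cup(x+A_{ij}^\pm)$ is connected. Part (b) below is the usual Aizenman--Lebowitz argument \cite{AL}.

\begin{lemma}\label{cav}
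\begin{enumerate}[(a)]
\item A cavity that meets a sheet contains an empty site of that sheet.
\item A cavity of diameter at least $r\geq1$ contains a cavity with diameter in $[r,4r]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By (S1), the first site of the cavity that lies on the sheet is not free at its turn. It is therefore empty.

(b) Take the first $t$ such that a component of $\{x_1,\dots,x_t\}$ has diameter at least $r$. All sites of this component are within sup distance $r+1$ of $x_t$.
\end{proof}

\begin{lemma}\label{nocav}
If $C\leq r\leq c\,\xi(\rho)^{1/2}$, the probability that the origin belongs to a cavity with diameter in $[r,4r]$ is at most $C\exp(-cr^{\alpha/4})$.
\end{lemma}

\begin{proof}
Such a cavity $\cK$ lies in $\Lambda_{4r}$ and contains sites $x,x'$ with $|x-x'|\geq r$. Since $\e_{ij}$ is antisymmetric, $\sum_iy_iH_i(y)=2|y|^2$ for all $y$. Hence $|H_i(x)-H_i(x')|\geq2r/\sqrt d$ for some $i$. There is thus a fixed family of at most $C$ intervals of length $r/(2\sqrt d)$, one of which lies strictly between $H_i(x)$ and $H_i(x')$.

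Apply Proposition~\ref{walls} to each $i$ and each interval of the family, with a dyadic radius between $4\sqrt d\,r$ and $8\sqrt d\,r$. Outside an event of the stated probability, $x$ and $x'$ are on opposite sides of a sheet whose sites in $\Lambda_{4r}$ are all occupied. By (S2), $\cK$ meets this sheet. This contradicts Lemma~\ref{cav}(a).
\end{proof}

\begin{lemma}\label{range}
Almost surely, for every $T$, if the tracer has jumped by time $T$ then its range up to time $T$ lies in a cavity of the initial configuration. Moreover, there is $C_1\geq1$ such that for $T\geq1$ and $L=C_1T$ this cavity can be taken inside $\Lambda_L$, outside an event of probability $Ce^{-cL}$.
\end{lemma}

\begin{proof}
Construct the process with independent rate one Poisson clocks on the oriented bonds. Call \emph{chronological} a sequence of sites, with consecutive terms at sup distance one, from which clocks ring at strictly monotone times in $[0,T]$. The expected number of such sequences with $n$ terms and a given first site is at most $(CT/n)^n$.

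Suppose that an initially occupied site $x$ first becomes empty at time $t$. Just before $t$ it is free, thanks to some empty sites at sup distance one. Call these sites the parents of $x$. They first became empty before $t$, possibly at time $0$. Lines of ancestors are chronological, apart from their last term. So every site emptied by time $T$ has finitely many ancestors. Any finite set of such sites melts together with its ancestors, as one sees by ordering them by the first time they are empty.

Once the tracer has jumped, every site of its range has been empty. The range is connected, so it lies in one component of a melting set. For the last claim, note that the trajectory of the tracer is also chronological. If $C_1$ is large, then with probability at least $1-Ce^{-cL}$ no chronological sequence with $\lfloor L/4\rfloor$ terms starts in $\Lambda_L$. The range and its ancestors then lie in $\Lambda_L$.
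\end{proof}

From now on fix $\beta\in(0,\alpha/8)$.

\begin{proposition}\label{caging}
Statement (ii) of Theorem~\ref{main} holds, and so do the two estimates up to time $T=e^{\xi^\beta}$ in statement (iii).
\end{proposition}

\begin{proof}
The existence of a cavity is a decreasing event, so Lemma~\ref{nocav} also holds under $\mu_0$.

Let $\rho\geq\rho_c$, so that $\xi=\infty$. Sum Lemma~\ref{nocav} over the scales $4^jr$. The origin belongs to a cavity of diameter at least $r$ with probability at most $C\exp(-cr^{\alpha/4})$. With Lemma~\ref{range} this gives the first bound of (ii).

Fix $r_1=r_1(d)$ for which this probability is at most $1/4$. By the Harris inequality, with probability at least $c$ the box $\Lambda_{r_1}$ is full and the origin is in no cavity of diameter at least $r_1$. The first site of a cavity is empty, so the origin is then in no cavity at all. Hence the tracer never jumps.

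Now let $\rho<\rho_c$ be close to $\rho_c$, so that $\xi$ is large by Lemma~\ref{length}. Put $L=C_1T$, and let $r_*=c\,\xi^{1/2}$ be the largest scale allowed in Lemma~\ref{nocav}. By Lemmata~\ref{cav}(b) and~\ref{nocav}, the probability that $\Lambda_L$ contains a cavity of diameter at least $r_*$ is at most
\[
CL^d\exp(-c\,\xi^{\alpha/8})\leq L^{-8}.
\]
Let $\Delta$ be the largest diameter smaller than $r_*$ of a cavity containing the origin, with $\Delta=0$ if there is none. Lemma~\ref{nocav} gives $\mu_0(\Delta\geq r)\leq C\exp(-cr^{\alpha/4})$. By Lemma~\ref{range},
\[
\sup_{t\leq T}|X_t|_\infty\leq\Delta\qquad\text{outside an event of probability }2L^{-8}.
\]
The number of jumps of the tracer is dominated by a Poisson variable of mean $2dT$. The Cauchy--Schwarz inequality on the exceptional event therefore gives $\E\sup_{t\leq T}|X_t|^2\leq C$.

Finally, repeat the Harris argument using only cavities contained in $\Lambda_L$. It gives $\P(X_t=0\text{ for all }t\leq T)\geq c-Ce^{-cL}\geq c/2$.
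\end{proof}

\section{Moving a hole}\label{s:hole}

The first lemma of this section is deterministic. It says that a large hole can fetch any nearby particle, unless a patch is in the way. We regard the particles as labelled.

\begin{lemma}\label{fetch}
There is an integer $K=K(d)$ such that the following holds for all integers $m\geq d$, with $R=Km$. Suppose that $B_{2R}$ contains no $m$-patch and that $B_R\setminus\{0\}$ is empty. Let $z$ be an occupied site with $R<|z|\leq R+m$. Then some allowed path inside $B_{2R}$ takes the particle from $z$ to $4e_1$ and returns every other particle to its initial position.
\end{lemma}

\begin{proof}
Let $\nu=z/|z|$ and $\cW=z+\Lambda_{\lambda m}$. We choose $\lambda$ large depending on $d$, and then $K$ large depending on $\lambda$. For $x\in\cW$,
\[
|x|\leq|z|+\nu\cdot(x-z)+\frac{|x-z|^2}{2|z|}\leq R+\tfrac32m+\nu\cdot(x-z).
\]
So the sites of $\cW$ with $\nu\cdot(x-z)\leq-2m$ are empty, and those with $\nu\cdot(x-z)\leq-3m$ lie in $B_{R-m}$. To \emph{extract} a particle means to slide it along a coordinate line, by allowed jumps inside $\cW$, to a site of the latter kind.

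\smallskip
\emph{Step 1: parking.} Call \emph{spots} the sites of $4\Z^d\cap B_{R/2}$. For $K$ large, they are far from $\cW$ and there are more than $|\cW|+2$ of them. After each extraction we walk the particle within $B_{R-m}$ to an unused spot other than $0$ and $4e_1$. We reserve $4e_1$ for the particle coming from $z$.

The walk can stay at sup distance at least $2$ from all the other spots. Indeed, the sites at sup distance exactly $2$ from a spot form a connected set, along which one can go around it. The walking particle then has no particle at sup distance one, so all its jumps are allowed.

Suppose that successive extractions eventually remove $z$. Once that particle is parked, undo the moves of all the others in reverse order. These jumps are allowed, since emptying $z$ only helps and $4e_1$ is never inspected. This is the required path.

It remains to extract $z$. We shift coordinates so that $z=0$; all particles of $\cW$ then satisfy $\nu\cdot x>-2m$. Put $\kappa=1/(4\sqrt d)$. There are two cases.

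\smallskip
\emph{Step 2: for every $i$, some pair $A_{ij}^\pm$ is contained in $\{v:\nu\cdot v\leq-\kappa\}$.} Let $\varphi(x)=\nu\cdot x+\kappa|x|/2$, and let $e$ be a signed basis vector with $\nu\cdot e\geq1/\sqrt d$. Adding $-e$, or a vector from one of these $d$ pairs, strictly decreases $\varphi$.

The particles of $\cW$ with $\varphi\leq0$ lie in $B_{4m/\kappa}$. Treat them in order of increasing $\varphi$. When the turn of $x$ comes, all sites of $\cW$ with a smaller value of $\varphi$ are empty. So the particle can slide in direction $-e$, and it is free at every site it visits. Since $\varphi(0)=0$, the particle at $z$ is extracted.

\smallskip
\emph{Step 3: for some $i$, no pair $A_{ij}^\pm$ is contained in $\{v:\nu\cdot v\leq-\kappa\}$.} The model is invariant under $x\mapsto-x$, so we may assume $\nu_i\geq0$. Put $f_j=\e_{ij}e_j$ for $j\neq i$. The assumption says that $-\nu_i-\kappa<\nu\cdot f_j<\kappa$. Since $|\nu|=1$, it follows that $\nu_i\geq1/(2\sqrt d)$ and
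\[
s_j:=-\frac{\nu\cdot f_j}{\nu_i}\in\Big[-\frac12,\frac32\Big].
\]

Write sites as $y+te_i$ with $y=\sum_{j\neq i}y_jf_j$, and put $s\cdot y=\sum_js_jy_j$. Let $g(y)$ be the smallest $t$ such that $y+te_i$ is an occupied site of $\cW$, with $g(y)=\infty$ if there is none. Let $\Delta(y)=g(y)-s\cdot y$. Since $\nu\cdot(y+te_i)=\nu_i(t-s\cdot y)$, we always have
\begin{equation}\label{floor}
\Delta(y)\geq-4\sqrt d\,m.
\end{equation}
Call $y$ \emph{active} if $|y|_\infty\leq20dm$ and $\Delta(y)\leq2dm$. For $\lambda$ large, the lowest particle over an active $y$ can be extracted in direction $-e_i$ as soon as both of the following hold:
\begin{enumerate}[(a)]
\item $g(y+f_j)\geq g(y)$ for all $j\neq i$;
\item $g(y+f_j)\geq g(y)+2$ or $g(y-f_j)\geq g(y)+1$, for some $j\neq i$.
\end{enumerate}
Indeed, $A_{ji}^-=\{-e_i,-e_i+f_j\}$. So by (a), no site visited by the particle is $j$-locked for any $j\neq i$. The pairs $A_{ij}^\pm$ are $\pm\{f_j,f_j+e_i\}$, so by (b) no such site is $i$-locked.

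Perform these extractions as long as possible, stopping if $z$ is removed. Suppose that it never is. In the final configuration $\Delta(0)\leq0$, and no active $y$ satisfies both (a) and (b).

We claim that (a) holds at every active $y$ with $|y|_\infty\leq m$. Otherwise $g(y')\leq g(y)-1$ for some $y'=y+f_j$. Then $\Delta(y')\leq\Delta(y)-1/2$, so $y'$ is active. It satisfies (b), and hence violates (a). Repeating this argument, we stay among active points and contradict \eqref{floor} within $12dm+1$ steps. This proves the claim.

Thus (b) fails at every active $y$ with $|y|_\infty\leq m$. For such $y$,
\[
g(y+f_j)-g(y)\in\{0,1\}\qquad\text{for all }j\neq i,
\]
and so $\Delta(y+f_j)\leq\Delta(y)+3/2$. By induction from $y=0$, every $y$ with coordinates in $\{0,\dots,m-1\}$ is active. The lowest particles over these points form an $m$-patch. These particles have not been moved, so we have contradicted the hypothesis.
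\end{proof}

\begin{remark}\label{transfer}
Let $z$ be occupied and $z'$ be empty, both in $B_{R+m}\setminus B_R$. Suppose that $\eta$ and $\eta^{zz'}$ satisfy the hypotheses of Lemma~\ref{fetch}. Follow the path given for $\eta$, and then the reverse of the path given for $\eta^{zz'}$. This transfers the particle from $z$ to $z'$ and restores all the others.
\end{remark}

A moving hole displaces particles, and we must make sure that this creates no patch. Let $\rho<\rho_c$, let $M$ be a large integer, and set
\[
n=M\xi(\rho),\qquad b=4dn+1,\qquad m=4db,\qquad R=Km.
\]
The \emph{tiles} $Q_v=bv+\Lambda_{2dn}$, $v\in\Z^d$, partition $\Z^d$. A tile is \emph{good} if it contains no $2n$-patch.

The base of a $2n$-patch contains a translate of $[0,n)^k$ by a vector of $n\Z^k$. For a patch in $Q_0$ there are at most $C$ choices for the direction $i$, for this translate, and for the window of length $n$ containing the height at its corner. So by Lemma~\ref{length},
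\begin{equation}\label{bad}
\mu(Q_v\text{ is not good})\leq C\pi_n\leq CM(0.3)^M.
\end{equation}

\begin{lemma}\label{tiles}
If all tiles meeting $B_{2R}$ are good, then $B_{2R}$ contains no $m$-patch.
\end{lemma}

\begin{proof}
Since $m\geq2b$, the base of an $m$-patch contains a cube of side $4n-1$ lying in the projection of a single tile. On this cube the function $g$ describing the sheet is monotone in each coordinate, and its oscillation is less than $b$. So this part of the patch meets at most two tiles, one on top of the other.

The center of the cube is a common corner of two subcubes of side $2n$. On one of them $g$ is at most its value at the center, and on the other it is at least that value. Over one of the two, the patch stays in a single tile. That tile is not good.
\end{proof}

The \emph{hole} is the union $\cH$ of the tiles $Q_v$ with $|bv|\leq R+2db$. For every signed basis vector $e$,
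\begin{equation}\label{hole}
B_R\subset\cH\cap(\cH+be),\qquad\cH\cup(\cH+be)\subset B_{R+m}.
\end{equation}
For each $e$, fix a bijection from the tiles of $(\cH+be)\setminus\cH$ to the tiles of $\cH\setminus(\cH+be)$.

\begin{lemma}\label{shift}
Suppose that all tiles meeting $B_{2R}$ are good and that $\cH\setminus\{0\}$ is empty. Then some allowed path inside $B_{2R}$ translates the content of each tile of $(\cH+be)\setminus\cH$ to the corresponding tile of $\cH\setminus(\cH+be)$, and restores all other particles. If the origin is occupied, its particle can afterwards be moved to $be$.
\end{lemma}

\begin{proof}
Transfer the particles one at a time. Between two transfers, each tile meeting $B_{2R}$ holds a subset of a good pattern and is therefore good. So by Lemma~\ref{tiles} and \eqref{hole}, Remark~\ref{transfer} applies to every transfer. A particle at the origin is alone in $B_R$ and can walk to $be$.
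\end{proof}

\section{Comparison with a percolation network and proof of Theorem~\ref{main}}\label{s:comp}

We keep $\rho<\rho_c$. Let $\omega(v)=1$ if $Q_v$ is good, and $\omega(v)=0$ otherwise. Under $\mu$ these variables are i.i.d. Call $v\in\Z^d$ \emph{open} if all tiles meeting $bv+B_{2R}$ are good. The dependence range of the open sites is bounded in terms of $d$. By \eqref{bad}, their density tends to $1$ as $M\to\infty$, uniformly in $\rho<\rho_c$. Shifting the hole from an open site, as in Lemma~\ref{shift}, does not change $\omega$.

\begin{proposition}\label{ergodic}
For $\rho<\rho_c$, both $\cL_{\rm env}$ and $\cL$ are ergodic.
\end{proposition}

\begin{proof}
Fix distinct sites $z,z'$. We show that, for almost every $\eta$ with $\eta(z)=1$ and $\eta(z')=0$, an allowed path transfers the particle from $z$ to $z'$ and restores all the others.

For $M$ large, $z,z'\in Q_0$. By (P1) and \eqref{bad}, with probability tending to $1$ as $M\to\infty$, the origin lies in an infinite cluster of open sites and $Q_0$ is also good in $\eta^{zz'}$. Given $\omega$, the tiles are independent, and each good tile is empty with the same positive probability. So, almost surely on this event, the cluster contains arbitrarily distant sites $v$ for which $\cH+bv$ is empty.

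Shift such a hole along an open path towards the origin, and stop just before it would cover $Q_0$. If its center is then $bv'$, \eqref{hole} gives $Q_0\subset bv'+(B_{R+m}\setminus B_R)$. The tile $Q_0$ has not been altered. The same shifts can be applied to $\eta^{zz'}$, and the two resulting configurations are joined by the transfer of Remark~\ref{transfer}. Undoing the shifts gives the desired path. If $z,z'\neq0$, the path returns a particle at the origin to the origin. It is then also a path from $\eta$ to $\eta^{zz'}$ for the process seen from the tracer.

A function in the kernel of either generator has zero Dirichlet form, so it is almost surely unchanged by allowed jumps. By the above it is invariant under all transpositions, or under all those fixing the origin. By the Hewitt--Savage law it is constant.
\end{proof}

To bound $D(\rho)$ from below we follow the scheme of \cite{BT}: we condition on a mobile pattern around the tracer and average over everything except $\omega$. Here the mobile pattern is the whole hole.

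Let $\mathcal A$ be the event that the origin is the only occupied site of $\cH$. Let $\mathcal O$ be the event that all tiles meeting $B_{2R}$ are good. For $\eta\in\mathcal A\cap\mathcal O$, perform the moves of Lemma~\ref{shift}, including the walk of the tracer to $be$. Let $\Theta_e\eta$ be the final configuration seen from the tracer.

\begin{lemma}\label{paths}
For every local $f$, every $u\in\R^d$ and every signed basis vector $e$,
\[
\mu\Big(\mathbf 1_{\mathcal O}\,[\,b\,u\cdot e+f(\Theta_e\eta)-f(\eta)]^2\ \Big|\ \mathcal A\Big)\leq e^{CR^d}\,\mathcal D_u(f).
\]
\end{lemma}

\begin{proof}
Let $V$ be the union of the tiles meeting $B_{2R}$. For each pattern $\zeta$ on $V$ compatible with $\mathcal A\cap\mathcal O$, fix a path as above. Erase its loops, so that no pair (pattern on $V$, position of the tracer) is repeated. Its length is then at most $S=|V|2^{|V|}$.

The quantity in square brackets is a telescopic sum along the path. Each summand is one of the increments appearing in $\mathcal D_u(f)$, evaluated at the current configuration seen from the tracer. The current pattern on $V$ has as many particles as $\zeta$, and hence the same probability. By translation invariance, the $\mu$-integral of the squared summand over $\{\eta|_V=\zeta\}$ is therefore at most $\rho\,\mathcal D_u(f)$.

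The Cauchy--Schwarz inequality and a sum over $\zeta$ bound the left-hand side of the lemma by $2^{|V|}S^2\rho\,\mathcal D_u(f)/\mu(\mathcal A)$. Finally, $\mu(\mathcal A)\geq\rho(1-\rho_c)^{|V|}$ and $|V|\leq CR^d$.
\end{proof}

\begin{lemma}\label{network}
There is a choice of $M$, depending only on $d$, such that for all bounded measurable $F$ and all unit vectors $u$,
\[
\sum_{e}\E\Big(\mathbf 1_{\{0\text{ open}\}}\,[\,b\,u\cdot e+F(\tau_e\omega)-F(\omega)]^2\Big)\geq cb^2,
\]
where the sum is over signed basis vectors.
\end{lemma}

\begin{proof}
We may assume that $|u_1|$ is the largest of the $|u_j|$. Consider the rectangle $\{0,\dots,2L\}\times\{0,\dots,L\}$ in the plane spanned by $e_1$ and $e_2$. Call an edge open if both its endpoints are open.

Suppose that there are fewer than $L/2$ edge-disjoint open crossings from left to right. By Menger's theorem, some self-avoiding dual path from bottom to top crosses fewer than $L/2$ open edges. If it crosses $\ell\geq L$ edges in all, at least half of them are closed. Let $p$ be the probability that a site is not open. By the bounded dependence range, the event in question has probability at most $2L\sum_{\ell\geq L}6^\ell p^{c\ell}$. For $M$ large this tends to $0$ as $L\to\infty$.

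Let $I(v,e)=b\,u\cdot e+F(\tau_{v+e}\omega)-F(\tau_v\omega)$. Along any crossing these increments add up, in absolute value, to at least $bL/\sqrt d-2\|F\|_\infty$. If there are $L/2$ edge-disjoint open crossings and $L$ is large, the Cauchy--Schwarz inequality gives
\[
(L/2)^2\big(bL/\sqrt d-2\|F\|_\infty\big)^2\leq CL^2\sum_{v,e}\mathbf 1_{\{v\text{ open}\}}I(v,e)^2,
\]
where $v$ ranges over the rectangle. Take expectations, use stationarity, divide by $L^4$ and let $L\to\infty$.
\end{proof}

\begin{proposition}\label{lower}
For $\rho<\rho_c$ and unit $u$, we have $u\cdot D(\rho)u\geq e^{-C\xi(\rho)^d}$.
\end{proposition}

\begin{proof}
Fix $M$ as in Lemma~\ref{network}, so that $R\leq C\xi(\rho)$. For $\omega\in\{0,1\}^{\Z^d}$, define a measure $\mu_\omega$ as follows. Inside $\cH$ the configuration is the one prescribed by $\mathcal A$. The tiles outside $\cH$ are independent, each with law $\mu$ conditioned to be good or not according to $\omega$. Averaging $\mu_\omega$ over $\omega$ gives $\mu(\cdot\,|\,\mathcal A)$.

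Suppose that $0$ is open in $\omega$. Then $\mu_\omega(\mathcal O)=1$. The tiles which the hole enters or leaves all have $\omega=1$, so $\Theta_e$ maps $\mu_\omega$ to $\mu_{\tau_e\omega}$.

Given a local $f$, put $F(\omega)=\mu_\omega(f)$. By Jensen's inequality, whenever $0$ is open in $\omega$,
\[
[\,b\,u\cdot e+F(\tau_e\omega)-F(\omega)]^2\leq\mu_\omega\big(\mathbf 1_{\mathcal O}[\,b\,u\cdot e+f(\Theta_e\eta)-f(\eta)]^2\big).
\]
Average over $\omega$ and sum over $e$. Lemmata~\ref{paths} and~\ref{network} give $cb^2\leq2d\,e^{CR^d}\mathcal D_u(f)$. We conclude by Propositions~\ref{KV} and~\ref{ergodic}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Lemmata~\ref{length} and~\ref{tents} give $0<\rho_c<1$. Statement (i) follows from Propositions~\ref{ergodic} and~\ref{lower}, and statement (ii) is part of Proposition~\ref{caging}. By Lemma~\ref{length} and Propositions~\ref{caging} and~\ref{lower}, all that remains of (iii) is the upper bound on $D(\rho)$.

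Condition on the configuration seen from the tracer at time $t$. By reversibility and the Markov property, $X_{2t}-X_t$ and $X_0-X_t$ are then independent and have the same law. Hence $\E[(X_{2t}-X_t)\cdot X_t]\leq0$, and so $\E|X_{2t}|^2\leq2\,\E|X_t|^2$. Take $T=e^{\xi^\beta}$. By Proposition~\ref{KV}, Fatou's lemma and Proposition~\ref{caging},
\[
2\operatorname{tr}D(\rho)\leq\liminf_{j\to\infty}\frac{\E|X_{2^jT}|^2}{2^jT}\leq\frac{\E|X_T|^2}{T}\leq Ce^{-\xi^\beta}.
\]
This proves (iii). Statement (iv) follows from (iii), Remark~\ref{OP} and Lemma~\ref{planar}.
\end{proof}

\end{document}
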